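\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eproof}{\hfill$\Box$\par\vskip 10pt}

\title{Algebraic lower bounds on the decay of Navier-Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how fast a nontrivial viscous flow can come to rest at infinity. In $\R^3$ we prove that every nonzero Leray solution with exponentially localized initial vorticity loses energy at an exact algebraic rate, and that at all large times its velocity has a nonzero algebraic tail in space. No smallness, symmetry or genericity is assumed. It follows that, in contrast with the plane, no nonzero global strong solution stays exponentially localized on a time interval. We also prove that a stationary flow in an exterior domain of $\R^n$, $n\ge2$, is constant if it approaches a constant faster than every power. The proofs use logarithmic convexity, a sign property of solenoidal Hermite fields, and a Carleman estimate in parabolic coordinates.
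\end{abstract}

\section{Introduction}

Consider an incompressible fluid governed by the Navier-Stokes equations
\begin{equation}\label{ns}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0.
\end{equation}
How fast can a nontrivial $u$ tend to zero, or to a constant, at infinity? Lin, Uhlmann and Wang \cite{luw} posed this question for bounded stationary solutions in an exterior domain, with bounded gradient if $n\ge3$. They measured the decay by
$$M(R)=\inf_{|x|=R}\int_{|y-x|<1}|u(y)|^2dy$$
and proved $M(R)\ge\exp(-CR^2\log R)$, far beyond the doubly exponential threshold of Dyer and Edmunds \cite{de}. Kow and Lin \cite{kl} lowered the power $2$ to $3/2$; see \cite{mwz} for a further gain in the plane. These works treat the vorticity equation as a linear equation with bounded coefficients, and such equations do have exponentially decaying solutions. We show in two basic settings that for the nonlinear system the fastest possible decay is a power.

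The first setting is the Cauchy problem in $\R^3$. Dobrokhotov and Shafarevich \cite{ds} and Brandolese and Meyer \cite{bm} showed that a localized flow develops a tail of size $|x|^{-4}$ unless $\int u_iu_j\,dx$ remains a multiple of the identity; see also \cite{bv}. Likewise, Schonbek \cite{sch} and Miyakawa and Schonbek \cite{ms} obtained algebraic lower bounds for the energy when certain moments do not vanish. These conditions can fail. Brandolese \cite{br} found flows with icosahedral symmetry that decay like $|x|^{-8}$. In the plane there is no algebraic tail in general, since
\begin{equation}\label{plane}
u=t^{-2}e^{-|x|^2/4t}(-x_2,x_1)
\end{equation}
solves \eqref{ns}, and similar flows exist in every even dimension \cite{sch}. To our knowledge it has remained open whether such flows exist in $\R^3$; see \cite{br,bs}. The far field has a complete asymptotic expansion \cite{mt}, and the question is whether all its terms can vanish.

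By a \emph{Leray solution} we mean a weak solution in the energy class which satisfies the energy inequality from time $0$ and from almost every later time, and also the local energy inequality of \cite{ckn}. One exists for every solenoidal datum in $L^2$. We call it a \emph{global strong solution} if $u\in C([0,\infty);H^1)$. Our main theorem applies in particular to every nonzero solenoidal datum in $C_0^\infty(\R^3)$.

\begin{theorem}\label{thm1}
Let $u$ be a Leray solution in $\R^3\times(0,\infty)$ with datum $u_0\in H^1$. Assume that $u_0\ne0$ and $e^{\delta|x|}\curl u_0\in L^2$ for some $\delta>0$. Then there are an integer $m\ge1$ and a time $T$ with the following properties.
\begin{itemize}
\item[(a)] The limit $\lim_{t\to\infty}t^{(2m+1)/4}\|u(t)\|_{2}$ exists and lies in $(0,\infty)$.
\item[(b)] For each $t\ge T$ there are an integer $N$ with $3\le N\le\max\{3,2m\}$, a nonzero homogeneous polynomial field $P$ of degree $N-1$, and $c>0$, such that
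\begin{equation}\label{tail}
u(x,t)=\frac{P(x)}{|x|^{2N-1}}+O(|x|^{-N-1}),\qquad M(R)\ge cR^{2-4N}
\end{equation}
for large $|x|$ and $R$. Here $M$ is computed for $u(\cdot,t)$.
\item[(c)] If $u$ is a global strong solution, the conclusion of (b) holds for all $t>0$ outside a set with no accumulation point in $(0,\infty)$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
A global strong solution in $\R^3$ which satisfies $|u(x,t)|\le Ce^{-\delta|x|}$ for some $\delta>0$ and all $t$ in an open interval vanishes identically.
\end{corollary}

The second setting is that of \cite{luw}, where we now allow any velocity at infinity. This includes the flow past an obstacle.

\begin{theorem}\label{thm2}
Let $\Omega\subset\R^n$, $n\ge2$, be a connected exterior domain and let $u$ be a smooth stationary solution of \eqref{ns} in $\Omega$. If $u_\infty\in\R^n$ and $u-u_\infty=O(|x|^{-N})$ at infinity for every $N$, then $u\equiv u_\infty$.
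\end{theorem}

No boundary condition is imposed. The potential flows $u_\infty+\nabla h$, with $h$ a decaying harmonic function, show that no single $N$ suffices. For $u_\infty=0$ the theorem reduces quickly to classical unique continuation. The substantial case is $u_\infty\neq0$, where there is a wake.

\begin{remark}
Three questions are left open. We do not decide whether a solution can remain in the Schwartz class when its vorticity decays more slowly than every exponential. For a solution that develops a singularity, we prove \eqref{tail} only at large times. Finally, Theorem~\ref{thm2} concerns decay in all directions and does not estimate $M(R)$.
\end{remark}

To prove Theorem~\ref{thm1} we first show that the vorticity is asymptotic to a \emph{nonzero} Hermite field. For this we use the Dirichlet quotients of Foias and Saut \cite{fs}, the scaling variables of Gallay and Wayne \cite{gw}, and a Gaussian frequency in the spirit of Poon \cite{poon}. The main new point is Lemma~\ref{sign}, by which such a profile always feeds a multipole of the far field. The profile in \eqref{plane} escapes because it is invariant under all rotations, and no nonzero smooth solenoidal field in $\R^3$ has this property.

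Section~2 contains the weighted estimates for the vorticity, and Section~3 treats multipoles and Hermite fields. Theorem~\ref{thm1} and its corollary are proved in Section~4, and Theorem~\ref{thm2} in Section~5.

\section{The vorticity equation and weighted estimates}

In Sections 2 and 4, $u$ is as in Theorem~\ref{thm1} and constants may depend on $u$ and $\delta$. The vorticity $\omega=\curl u$ satisfies
\begin{equation}\label{vort}
\partial_t\omega-\Delta\omega=\curl(u\times\omega)=-u\cdot\nabla\omega+\omega\cdot\nabla u .
\end{equation}
Also $u=K*\omega$, where the entries of the Biot-Savart kernel $K$ are constant multiples of $x_i/|x|^3$. Thus $\|K*f\|_6\le C\|f\|_2$ and $\|K*f\|_2\le C\|f\|_{6/5}$. We use the following known facts.

\begin{itemize}
\item[(F1)] \cite{leray,masuda} There are $0<T_0<T_1$ such that $u$ is a smooth function of $t\in(0,T_0]\cup[T_1,\infty)$ with values in every $H^j$, and is real analytic in $x$ at these times. Moreover $u\in C([0,T_0];H^1)\cap L^1(0,T_0;W^{1,\infty})$, and
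\begin{equation}\label{dec}
\|\nabla^ju(t)\|_\infty\le C_jt^{-3/4-j/2}\qquad(t\ge T_1).
\end{equation}
For \eqref{dec}, choose by the energy inequality a time $t'\in[t/4,t/2]$ with $\|u(t')\|_6\le Ct^{-1/2}$. Then apply the local theory in $L^6$, whose lifespan is at least $ct^2$, and weak-strong uniqueness.

\item[(F2)] \cite{ckn,ess2} For $0<t_1<t_2$ there is $R$ such that all spatial derivatives of $u$ are bounded and continuous in $\{|x|\ge R\}\times[t_1,t_2]$.

\item[(F3)] \cite{ess1} Let $v$, $\nabla v$, $\nabla^2v$, $\partial_tv$ be bounded in $\{|x|>R\}\times[t_1,t_2]$. If $|\partial_tv-\Delta v|\le C(|v|+|\nabla v|)$ there and $v(\cdot,t_2)=0$, then $v=0$ in this region.

\item[(F4)] \cite{masuda,ft} If $t_0>0$, a strong solution extends to a bounded holomorphic $H^3$-valued function on a sector $\{t_0+\rho e^{i\theta}:0<\rho<\rho_0,\ |\theta|<\pi/4\}$, where $\rho_0$ depends only on a bound for $\|u(t_0)\|_{H^3}$.
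\end{itemize}

\begin{lemma}\label{loc}
For $t\ge T_1+1$ we have $\omega(t)\ne0$ and
\begin{equation}\label{expb}
\|e^{\delta|x|}\omega(t)\|_2+\big\|e^{\delta|x|}(|\omega|+|\nabla\omega|)(t)\big\|_\infty\le C\exp(\delta^2t+Ct^{1/4}).
\end{equation}
\end{lemma}

\pf If $\omega(t)=0$, then (F2) and (F3) show that at each time in $(0,T_0]$ the vorticity vanishes outside a ball. By analyticity it vanishes everywhere at these times. Hence $u_0=0$, which is excluded.

Let $\phi=\delta\min\{|x|,2\rho-|x|\}$, so that $|\nabla\phi|\le\delta$. On $(0,T_0]$ and on $[T_1,\infty)$, testing \eqref{vort} with $e^{2\phi}\omega$ gives
$$\frac12\frac{d}{dt}\|e^\phi\omega\|_2^2\le\big(\delta^2+\delta\|u\|_\infty+\|\nabla u\|_\infty\big)\|e^\phi\omega\|_2^2 .$$
On $[T_0,T_1]$ we make the same computation for $\chi\omega$, where $\chi$ vanishes on the ball from (F2) and equals $1$ outside a larger ball. The coefficients are bounded on the support of $\chi$, and the cut-off produces a bounded source with compact support. Gronwall's inequality, \eqref{dec} and the limit $\rho\to\infty$ give the $L^2$ bound in \eqref{expb} for $t\ge T_1$. The pointwise bound follows from interior parabolic estimates on unit cylinders.
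\eproof

The next lemma is the standard logarithmic convexity argument; compare \cite{fs,ghi}.

\begin{lemma}\label{freq}
Let $A\ge0$ be self-adjoint on a real Hilbert space. Let $w\in C^1([s_0,\infty);D(A))$ satisfy $w(s_0)\ne0$ and
$$\|w'+Aw\|\le a(s)\big(\|w\|+\|A^{1/2}w\|\big),$$
where $a$ is continuous, square integrable and tends to $0$. Then $w$ never vanishes, $\nu=\langle Aw,w\rangle/\|w\|^2$ has a finite limit $\Lambda$, and $s^{-1}\log\|w(s)\|\to-\Lambda$.
\end{lemma}

\pf Put $F=w'+Aw$. As long as $w\neq0$,
$$\nu'=\frac{2\langle(A-\nu)w,F\rangle-2\|(A-\nu)w\|^2}{\|w\|^2}\le\frac{\|F\|^2}{2\|w\|^2}\le a^2(1+\nu).$$
So $\log(1+\nu)-\int_{s_0}^sa^2$ is nonincreasing and bounded below. In particular $\nu$ is bounded, and $(\log\|w\|)'=-\nu+O(a)$. All the assertions follow.
\eproof

\section{Multipoles and Hermite fields}

Let $\mathcal H_l$ be the space of real homogeneous harmonic polynomials of degree $l\ge1$ on $\R^3$. For $h\in\mathcal H_l$ the components of $x\times\nabla h$ lie in $\mathcal H_l$, and
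\begin{equation}\label{curlh}
\curl(x\times\nabla h)=-(l+1)\nabla h .
\end{equation}
Define the multipole moment
$$J_h=\int_{\R^3}\omega\cdot(x\times\nabla h)\,dx .$$
By \eqref{vort}, \eqref{expb} and \eqref{curlh}, for $t\ge T_1+1$,
\begin{equation}\label{Jdot}
J_h'(t)=-(l+1)\int_{\R^3}(u\times\omega)\cdot\nabla h\,dx .
\end{equation}
For $l=2$ this identity underlies the relations of \cite{ds}. The following lemma concerns a single time.

\begin{lemma}\label{far}
Let $u\in H^1(\R^3)$ be solenoidal with $|\omega|\le Ce^{-\delta|x|}$. If $J_h\ne0$ for some $h\in\mathcal H_l$, then \eqref{tail} holds with some $N$, $3\le N\le l+2$.
\end{lemma}

\pf Let $v_R=K*(\omega1_{B_{R/4}})$. This field is harmonic outside $\overline{B}_{R/4}$, and $|u-v_R|\le Ce^{-\delta R/8}$. Taylor's formula gives, for $R/2\le|x|\le2R$,
\begin{equation}\label{mult}
v_R=\sum_{j=0}^lw_j+O(R^{-l-3}),\qquad w_j(x)=\sum_{|\alpha|=j}\frac{(-1)^j}{\alpha!}\partial^\alpha K(x)\int y^\alpha\omega(y)\,dy .
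\end{equation}
Each $w_j$ is a homogeneous polynomial field of degree $j+1$ divided by $|x|^{2j+3}$. Since $\omega$ is solenoidal, $\int\omega=0$ and $w_0=0$.

Let $\psi$ be a standard cut-off function equal to $1$ on $B_R$ and supported in $B_{2R}$. By \eqref{curlh} and $\nabla\cdot u=0$,
$$\int\psi\,\omega\cdot(x\times\nabla h)=\int u\cdot\big[\nabla\psi\times(x\times\nabla h)+(l+1)h\nabla\psi\big].$$
If all the $w_j$ in \eqref{mult} were zero, the right side would be $O(1/R)$ and $J_h$ would vanish. So there is a first nonzero term $w_{N-2}=P/|x|^{2N-1}$, with $3\le N\le l+2$. This proves the first half of \eqref{tail}.

A nonzero polynomial of degree $N-1$ vanishes to order at most $N-1$ at any point. Hence $\max_{j\le N-1}|\nabla^jw_{N-2}|\ge c$ on the unit sphere. The harmonic fields $R^Nv_R(R\,\cdot)$ converge to $w_{N-2}$ near that sphere, together with all derivatives. Thus, for $|x|=R$ large,
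$$cR^{1-2N}\le\max_{j\le N-1}|\nabla^jv_R(x)|\le C\|v_R\|_{L^2(B_1(x))}.$$
As $u-v_R$ is exponentially small, the bound for $M(R)$ follows.
\eproof

Put $G(y)=e^{-|y|^2/4}$. Let $\mathcal E_m$ be the space of solenoidal \emph{Hermite fields} $Q(\nabla)G$, where $Q$ is a real homogeneous polynomial field of degree $m$. The classical toroidal-poloidal decomposition takes the following form.

\begin{lemma}\label{herm}
We have $\mathcal E_0=\{0\}$. For $m\ge1$ every $W\in\mathcal E_m$ can be written as
\begin{equation}\label{decomp}
W=\sum_{l=1}^m\curl^{m-l}(G\,y\times\nabla h_l),\qquad h_l\in\mathcal H_l .
\end{equation}
\end{lemma}

\pf The field $Q(\nabla)G$ is solenoidal exactly when $\xi\cdot Q(\xi)\equiv0$. Therefore
$$\dim\mathcal E_m=3\binom{m+2}{2}-\binom{m+3}{2}=m(m+2)=\sum_{l=1}^m\dim\mathcal H_l .$$
Since $Y(\nabla)G=(-\frac12)^lYG$ for $Y\in\mathcal H_l$, each term of \eqref{decomp} lies in $\mathcal E_m$. The map from $h_l$ to its term commutes with rotations. It is injective, because $\curl$ is injective on solenoidal Schwartz fields. The $\mathcal H_l$ are inequivalent irreducible representations of $SO(3)$, so the sum of the images is direct. By the dimension count it is all of $\mathcal E_m$.
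\eproof

\begin{lemma}\label{sign}
Let $U=\sum_{j=1}^l\curl^{k_j}(G\,y\times\nabla h_j)$, where $k_j\ge0$, $h_j\in\mathcal H_j$ and $h_l\neq0$. Then there is $h\in\mathcal H_{2l}$ such that
$$\int_{\R^3}(U\times\curl U)\cdot\nabla h\,dy\ne0 .$$
\end{lemma}

\pf We have $U\times\curl U=\frac12\nabla|U|^2-U\cdot\nabla U$ and $\Delta h=0$, so the integral equals $\int U_iU_j\partial_i\partial_jh$. Put $z=y_1+iy_2$ and $\zeta=(1,i,0)$. The dot product is extended bilinearly to complex vectors. The real and imaginary parts of $z^{2l}$ lie in $\mathcal H_{2l}$, so it suffices to prove that
$$I=\int_{\R^3}(\zeta\cdot U)^2z^{2l-2}\,dy\neq0$$
in some rotated system of coordinates.

Let $\theta=\arg z$. Split $h_j$ into harmonic polynomials that depend on $\theta$ through $e^{ik\theta}$, $|k|\le j$. The part of $h_l$ with $k=-l$ is $b\bar z^l$ for some constant $b$. The rotations of $\bar z^l$ span the complexification of $\mathcal H_l$, so after a rotation we may assume $b\ne0$.

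A part with index $k$ contributes to $U$ a field whose cylindrical components depend on $\theta$ through $e^{ik\theta}$. It therefore contributes the mode $e^{i(k+1)\theta}$ to $\zeta\cdot U$. Two parts with indices $k,k'$ give the mode $e^{i(k+k'+2l)\theta}$ in the integrand of $I$. This has zero mean unless $k=k'=-l$. Hence
$$I=b^2\int(\zeta\cdot U^*)^2z^{2l-2}\,dy,\qquad U^*=\curl^{k_l}(G\,y\times\nabla\bar z^l).$$

On solenoidal fields $\curl^2=-\Delta$. Also, with $r=|y|$,
$$\Delta(g(r)Y)=\Big(g''+\frac{2l+2}{r}g'\Big)Y\qquad(Y\in\mathcal H_l).$$
So $U^*$ is either $g\,y\times\nabla\bar z^l$ or its curl, where $g$ is $G$ times a nonzero \emph{real} polynomial in $r^2$. Note that $\nabla\bar z^l=l\bar z^{l-1}\bar\zeta$, $\zeta\cdot\bar\zeta=2$ and $\bar\zeta\times\zeta=(0,0,2i)$.

In the first case $\zeta\cdot U^*=2il\,g\,y_3\bar z^{l-1}$, and
$$I=-4l^2b^2\int g^2y_3^2|z|^{4l-4}dy\ne0 .$$
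In the second case \eqref{curlh} gives
$$U^*=-\big((l+1)g+rg'\big)\nabla\bar z^l+l\,\frac{g'}{r}\,\bar z^l\,y .$$
Thus $\zeta\cdot U^*=l\bar z^{l-1}\gamma$ with the real function
$$\gamma=\frac{g'}{r}|z|^2-2(l+1)g-2rg' .$$
If $\gamma\equiv0$, then varying $|z|$ at fixed $r$ gives $g'\equiv0$, which is false. Hence $I=l^2b^2\int\gamma^2|z|^{4l-4}dy\neq0$.
\eproof

\section{Proof of Theorem \ref{thm1}}

\noindent{\bf Step 1: the decay in time is not exponential.} By \eqref{vort} and \eqref{dec}, Lemma~\ref{freq} applies to $\omega$ with $A=-\Delta$ on $L^2$ and $a=Ct^{-3/4}$. Thus
$$\|\nabla\omega\|_2^2/\|\omega\|_2^2\to\Lambda,\qquad\|\omega(t)\|_2=e^{-\Lambda t+o(t)} .$$
We claim that $\Lambda=0$. Suppose that $\Lambda>0$. For small $\varepsilon>0$, H\"older's inequality and \eqref{expb} give
$$\|e^{\varepsilon|x|}u\times\omega\|_1\le C_\varepsilon\|u\|_6\|e^{2\varepsilon|x|}\omega\|_2\le C_\varepsilon\|\omega\|_2^{2-2\varepsilon/\delta}\|e^{\delta|x|}\omega\|_2^{2\varepsilon/\delta}\le Ce^{-7\Lambda t/4}.$$
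The Fourier transform of \eqref{vort} is
\begin{equation}\label{four}
\partial_t\big(e^{t\xi\cdot\xi}\hat\omega\big)=e^{t\xi\cdot\xi}\,i\xi\times\widehat{u\times\omega}.
\end{equation}
Hence, as $t\to\infty$, $e^{t\xi\cdot\xi}\hat\omega(\xi,t)$ converges uniformly to a holomorphic function on the convex set
$$\{\xi\in\mathbb C^3:\ |{\rm Im}\,\xi|<\varepsilon,\ |{\rm Re}\,\xi|^2<3\Lambda/2\}.$$
On the real ball $|\xi|^2\le\Lambda/2$ it converges to zero in $L^2$. So the limit is identically zero. Integrating \eqref{four} from $t$ to $\infty$, we find
$$|\hat\omega(\xi,t)|\le Ce^{-7\Lambda t/4}\qquad\text{for real }\xi\text{ with }|\xi|^2\le5\Lambda/4 .$$
These frequencies thus carry a vanishing fraction of $\|\omega\|_2^2$. It follows that $\liminf\|\nabla\omega\|_2^2/\|\omega\|_2^2\ge5\Lambda/4$, a contradiction. We have proved
\begin{equation}\label{subexp}
\|\omega(t)\|_2=e^{o(t)} .
\end{equation}

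\medskip\noindent{\bf Step 2: a nonzero Hermite profile.} Let $\chi(x,t)=\chi_0(|x|-2\delta t)$, where $\chi_0$ is smooth, equals $1$ on $(-\infty,0]$ and vanishes on $[1,\infty)$. Then $\chi\omega$ satisfies the linear equation $\partial_tv-\Delta v=-u\cdot\nabla v+v\cdot\nabla u+E$ with
$$E=(\partial_t\chi-\Delta\chi+u\cdot\nabla\chi)\omega-2\nabla\chi\cdot\nabla\omega .$$
The support of $E$ lies in $2\delta t\le|x|\le2\delta t+1$, where $e^{|x|^2/8t}\le Ce^{\delta^2t/2}$. So \eqref{expb} gives, for each $j$,
\begin{equation}\label{err}
\|e^{|x|^2/8t}E\|_2\le e^{-\delta^2t/2+o(t)},\qquad\|(1+|x|)^j(1-\chi)\omega\|_2\le e^{-\delta^2t+o(t)} .
\end{equation}

Put $s=\log t$ and $V(y,s)=t^{3/2}(\chi\omega)(\sqrt t\,y,t)$. We work in $X=L^2(e^{|y|^2/4}dy)$ with
$$A=-\Delta-\tfrac12y\cdot\nabla-\tfrac32 .$$
This is the harmonic oscillator conjugated by $e^{|y|^2/8}$. It is self-adjoint with compact resolvent. Its eigenvalues are $j/2$, $j\ge0$, with eigenfunctions $\partial^\alpha G$, $|\alpha|=j$. Moreover
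$$\|\nabla V\|_X^2=\langle AV,V\rangle_X+\tfrac32\|V\|_X^2 .$$
The field $F=\partial_sV+AV$ satisfies
$$|F|\le t^{1/2}\|u\|_\infty|\nabla V|+t\|\nabla u\|_\infty|V|+t^{5/2}|E(\sqrt t\,y,t)| .$$
By \eqref{subexp} and \eqref{err}, $\|V\|_X\ge e^{-o(t)}$. So the last term has norm at most $e^{-s/4}\|V\|_X$ for large $s$. With \eqref{dec} we obtain
$$\|F\|_X\le Ce^{-s/4}\big(\|V\|_X+\|A^{1/2}V\|_X\big).$$
By Lemma~\ref{freq}, the quotient $\|A^{1/2}V\|_X/\|V\|_X$ is bounded, and there is a finite $\mu$ such that
\begin{equation}\label{mu}
\|V\|_X=e^{-\mu s+o(s)},\qquad\|F\|_X\le Ce^{-(\mu+1/5)s}.
\end{equation}

Now apply Duhamel's formula on the spectral subspaces of $A$. The part of $V$ with spectrum above $\mu+\frac1{10}$ is $O(e^{-(\mu+1/10)s})$. For each eigenvalue $j/2\le\mu+\frac1{10}$, the corresponding component is $e^{-js/2}W_j+O(e^{-(\mu+1/5)s})$, with $W_j$ in the eigenspace. By \eqref{mu}, some $W_j$ is nonzero, and the first such index $j=m$ satisfies $m/2=\mu$. Writing $W=W_m$, we have $e^{ms/2}V\to W\ne0$ in $X$.

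Together with \eqref{err}, this gives, for every $j$,
\begin{equation}\label{conv}
t^{(m+3)/2}\omega(\sqrt t\,\cdot,t)\to W\quad\text{in }L^2\big((1+|y|)^jdy\big).
\end{equation}
In particular $W$ is solenoidal, so $W\in\mathcal E_m$ and $m\ge1$. The convergence also holds in $L^{6/5}$. Hence
\begin{equation}\label{convu}
t^{(m+2)/2}u(\sqrt t\,\cdot,t)\to U:=K*W\ne0\quad\text{in }L^2 .
\end{equation}
This proves (a).

\medskip\noindent{\bf Step 3: a nonzero multipole.} Write $W$ as in \eqref{decomp}.

Suppose first that $h_m\ne0$, and take $h=h_m$. Each term of \eqref{decomp} with $l<m$ is the curl of a solenoidal Schwartz field. By \eqref{curlh} it is orthogonal to $y\times\nabla h$. So \eqref{conv} gives
$$J_h(t)\to\int G\,|y\times\nabla h|^2dy>0 .$$

Suppose now that $h_m=0$, and let $l\le m-1$ be the largest index with $h_l\neq0$. Then
$$U=\sum_{j=1}^l\curl^{m-1-j}(G\,y\times\nabla h_j).$$
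Let $h\in\mathcal H_{2l}$ be given by Lemma~\ref{sign}. By \eqref{Jdot}, \eqref{conv} and \eqref{convu},
$$t^{m-l+3/2}J_h'(t)\to-(2l+1)\int(U\times W)\cdot\nabla h\,dy\neq0 .$$
So $J_h$ is strictly monotone for large $t$, and it vanishes at most once there.

In both cases we have found one polynomial $h$, of degree at most $\max\{m,2m-2\}$, such that $J_h(t)\ne0$ for all large $t$. Lemma~\ref{far} gives (b).

\medskip\noindent{\bf Step 4: global strong solutions.} Here the proof of Lemma~\ref{loc} shows that $e^{\delta|x|}\omega(t)\in L^2\cap L^\infty$ for every $t>0$. Every $t>0$ lies in one of the sectors of (F4). Along a ray $t_0+\rho e^{i\theta}$ in that sector, $u$ and $\nabla u$ are bounded. With $\phi$ as in Lemma~\ref{loc},
\begin{align*}
\frac12\frac d{d\rho}\|e^\phi\omega\|_2^2&\le-\cos\theta\,\|e^\phi\nabla\omega\|_2^2+C\|e^\phi\nabla\omega\|_2\|e^\phi\omega\|_2+C\|e^\phi\omega\|_2^2\\
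&\le C\|e^\phi\omega\|_2^2 ,
\end{align*}
where $C$ is independent of $\theta$ and of the truncation in $\phi$. Thus $\|e^{\delta|x|}\omega\|_2$ is bounded in the sector. There $J_h$ is the uniform limit of the corresponding integrals over balls, and these are holomorphic. So $J_h$ is real analytic on $(0,\infty)$. By Step 3 it is not identically zero, so its zeros are isolated. Lemma~\ref{far} gives (c).
\eproof

\noindent{\bf Proof of Corollary \ref{cor}.} Fix $t_0>0$ in the interval. Since $u(t_0)\in H^2$, integration by parts gives
$$\int e^{\delta|x|/2}|\nabla u(t_0)|^2\le\int e^{\delta|x|/2}|u(t_0)|\big(|\Delta u(t_0)|+\delta|\nabla u(t_0)|\big)<\infty .$$
If $u(t_0)\neq0$, then Theorem~\ref{thm1}(c), applied from time $t_0$, contradicts the assumed decay. So $u$ vanishes on the interval, and $u\equiv0$ by (F4).
\eproof

\section{Proof of Theorem \ref{thm2}}

As in \cite{luw}, we use the vorticity matrix $q=(\partial_iu_j-\partial_ju_i)$. It satisfies
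\begin{equation}\label{q}
|\Delta q-u\cdot\nabla q|\le C|\nabla u||q| .
\end{equation}
By interior estimates and interpolation, all derivatives of $u-u_\infty$ decay faster than every power. It suffices to show that $q$ vanishes on an open set. Indeed, $u$ is real analytic, so in that case $q\equiv0$ and $u-u_\infty$ is harmonic. Its expansion in spherical harmonics at infinity then shows that it is zero.

If $u_\infty=0$, the Kelvin transform $q^*=|x|^{2-n}q(x/|x|^2)$ vanishes to infinite order at the origin and satisfies $|\Delta q^*|\le C(|q^*|+|\nabla q^*|)$. So it vanishes near the origin, by Aronszajn's strong unique continuation theorem \cite{ar}. From now on let $u_\infty\ne0$. After a rotation and a scaling, $u_\infty=e_1$.

Put $r=|x|$, $\sigma=(r+x_1)/2$ and $\eta=(r-x_1)/2$. We first check that the vorticity decays exponentially away from the wake, a fact that goes back to \cite{clark}:
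\begin{equation}\label{wake}
|q|\le Ce^{-3\eta/4}\quad\text{for large }r .
\end{equation}
For a function $\Theta(\eta)$ we have
$$(-\Delta+\partial_1)\Theta=\frac1r\Big[-\eta\Theta''-\Big(\frac{n-1}2+\eta\Big)\Theta'\Big].$$
For both $\Theta_1=e^{-3\eta/4}$ and $\Theta_2=(1+\eta)^{-1/2}$, this is at least $\Theta/(6r)$, and $|\nabla\Theta|\le\Theta$. So both are strict supersolutions of $L=-\Delta+u\cdot\nabla-C|\nabla u|$ for $r\ge r_0$, with $r_0$ large. By \eqref{q}, $L|q|\le0$ where $q\ne0$. Therefore $|q|/(\Theta_1+\varepsilon\Theta_2)$ has no positive interior maximum in $r>r_0$. It also tends to zero at infinity. Letting $\varepsilon\to0$ gives \eqref{wake}, and interior estimates give the same bound for all derivatives of $q$.

We now use the parabolic coordinates $(\sigma,y)\in(0,\infty)\times\R^{n-1}$ defined by
$$x=\big(\sigma-|y|^2/4,\ \sqrt\sigma\,y\big),\qquad\eta=|y|^2/4,\qquad r=\sigma+\eta .$$
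Let $\nabla_\theta$ denote the family of rotation fields $y_i\partial_j-y_j\partial_i$, $i<j$, and let $\Delta_\theta$ be the sum of their squares. Then
\begin{equation}\label{par}
\begin{split}
r\Delta&=\sigma\partial_\sigma^2+\frac{n-1}2\partial_\sigma+\Delta_y+\frac1{4\sigma}\Delta_\theta,\\
r|\nabla f|^2&=\sigma|\partial_\sigma f|^2+|\nabla_yf|^2+\frac1{4\sigma}|\nabla_\theta f|^2 .
\end{split}
\end{equation}
Below, primes denote $\partial_\sigma$, and norms and inner products are those of $L^2(dy)$. Put $c_n=(n-1)(n-5)/16$ and
\begin{gather*}
B=-\Delta_y+\frac{|y|^2}{16}-\frac1{4\sigma}\Delta_\theta,\qquad\mathcal Pz=z''-\frac14z-\frac1\sigma Bz-\frac{c_n}{\sigma^2}z,\\
\mathcal Q(z)=\|z\|^2+\|z'\|^2+\langle Bz,z\rangle .
\end{gather*}
Note that $B\ge0$ and $B'\le0$. For $\lambda\ge1$ and $\sigma\ge4$, define the weight $\varphi(\sigma)$, up to a constant, by
$$\varphi'=\Big(\frac14+\frac\tau\sigma\Big)^{1/2},\qquad\tau=\lambda(1-\sigma^{-1/2}).$$

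\begin{lemma}\label{carl}
There are $\sigma_0\ge4$ and $C$, depending only on $n$, with the following property. If $\lambda\ge1$, $z$ vanishes for $\sigma\le\sigma_0$, and $e^{\sigma/2}z$ is a Schwartz function of $(\sigma,y)$, then
\begin{equation}\label{carleq}
\int\sigma^{-3}e^{2\varphi}\mathcal Q(z)\,d\sigma\le C\int\sigma e^{2\varphi}\|\mathcal Pz\|^2d\sigma .
\end{equation}
\end{lemma}

\pf Since $\lambda/2\le\tau\le\lambda$, direct differentiation gives
$$\frac12\le\varphi'\le\frac12+\frac\lambda\sigma,\qquad\varphi'^2\le\lambda,\qquad|\varphi''|+\sigma|\varphi'''|\le C\lambda\sigma^{-2}.$$
The factor $e^{\varphi-\sigma/2}$ and its derivatives grow at most polynomially, so $w=e^\varphi z$ is a Schwartz function. Put
$$f=e^\varphi\mathcal Pz=w''-2\varphi'w'-\varphi''w+\frac1\sigma\Big(\tau-B-\frac{c_n}\sigma\Big)w .$$
Integration by parts gives
\begin{align*}
-2\int\sigma\langle f,w'\rangle={}&\int(1+4\sigma\varphi')\|w'\|^2-\int\langle B'w,w\rangle\\
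&+\int\Big(\tau'-(\sigma\varphi'')'+\frac{c_n}{\sigma^2}\Big)\|w\|^2 .
\end{align*}
Here $\tau'=\frac\lambda2\sigma^{-3/2}$. So the last coefficient is at least $\frac\lambda4\sigma^{-3/2}$ if $\sigma_0$ is large. By the Cauchy-Schwarz inequality,
\begin{equation}\label{c1}
\int\Big(\sigma\|w'\|^2+\frac\lambda4\sigma^{-3/2}\|w\|^2\Big)\le\int\sigma\|f\|^2 .
\end{equation}
Pairing $f$ with $\sigma^{-2}w$ and integrating the term $w''$ by parts, we also get
$$\int\sigma^{-3}\langle Bw,w\rangle\le C\int\sigma^{-2}\big(\|w'\|^2+\lambda\|w\|^2+\|f\|^2\big).$$
Finally, $e^\varphi\|z'\|\le\|w'\|+\sqrt\lambda\|w\|$. These two bounds and \eqref{c1} prove \eqref{carleq}.
\eproof

We apply the lemma to $z=\sigma^{(n-1)/4}Z$, where $Z=e^{-x_1/2}q$. By \eqref{q} and the decay of $u-e_1$,
$$|(\Delta-\tfrac14)Z|\le Cr^{-6}(|Z|+|\nabla Z|)\quad\text{for large }r .$$
By \eqref{par}, $\mathcal Pz=\sigma^{(n-1)/4}\,\frac r\sigma\,(\Delta-\frac14)Z$. Since $r\ge\sigma$, it follows that
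\begin{equation}\label{zineq}
\|\mathcal Pz\|^2\le C\sigma^{-10}\mathcal Q(z)\quad\text{for large }\sigma .
\end{equation}
Moreover $e^{\sigma/2}z=\sigma^{(n-1)/4}e^{\eta/2}q$, and
$$e^{\eta/2}|\nabla^jq|=\big(e^{3\eta/4}|\nabla^jq|\big)^{2/3}|\nabla^jq|^{1/3}$$
decays faster than every power of $r$, by \eqref{wake}. So $\chi z$ is admissible in Lemma~\ref{carl}, where $\chi(\sigma)$ is smooth, vanishes for $\sigma\le\sigma_1$ and equals $1$ for $\sigma\ge\sigma_1+1$.

Fix $\sigma_1\ge\sigma_0$ so large that the term coming from \eqref{zineq} is absorbed by the left side of \eqref{carleq}. This choice does not depend on $\lambda$. The remaining terms are supported in $[\sigma_1,\sigma_1+1]$, and $\varphi$ is increasing. Hence
$$\int_{\sigma_1+2}^\infty\sigma^{-3}\|z\|^2d\sigma\le C\exp\big(-2\varphi(\sigma_1+2)+2\varphi(\sigma_1+1)\big)\le Ce^{-c\sqrt\lambda},$$
with $C$ and $c>0$ independent of $\lambda$. Letting $\lambda\to\infty$, we conclude that $q=0$ for $\sigma>\sigma_1+2$. This proves Theorem~\ref{thm2}.
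\eproof

\begin{thebibliography}{99}
\bibitem{ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, J. Math. Pures Appl. 36 (1957).
\bibitem{br} L. Brandolese, Space-time decay of Navier-Stokes flows invariant under discrete rotation groups, Math. Ann. 329 (2004).
\bibitem{bm} L. Brandolese and Y. Meyer, On the instantaneous spreading for the Navier-Stokes system in the whole space, ESAIM Control Optim. Calc. Var. 8 (2002).
\bibitem{bs} L. Brandolese and M. E. Schonbek, Large time behavior of the Navier-Stokes flow, in: Handbook of Mathematical Analysis in Mechanics of Viscous Fluids, Springer, 2018.
\bibitem{bv} L. Brandolese and F. Vigneron, New asymptotic profiles of nonstationary solutions of the Navier-Stokes system, J. Math. Pures Appl. 88 (2007).
\bibitem{ckn} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier-Stokes equations, Comm. Pure Appl. Math. 35 (1982).
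\bibitem{clark} D. C. Clark, The vorticity at infinity for solutions of the stationary Navier-Stokes equations in exterior domains, Indiana Univ. Math. J. 20 (1971).
\bibitem{ds} S. Yu. Dobrokhotov and A. I. Shafarevich, Some integral identities and remarks on the decay at infinity of the solutions to the Navier-Stokes equations in the entire space, Russian J. Math. Phys. 2 (1994).
\bibitem{de} R. H. Dyer and D. E. Edmunds, work on the asymptotic behaviour of solutions of the stationary Navier-Stokes equations, as quoted in \cite[Section 1]{luw}.
\bibitem{ess1} L. Escauriaza, G. Seregin and V. \v Sver\'ak, Backward uniqueness for parabolic equations, Arch. Ration. Mech. Anal. 169 (2003).
\bibitem{ess2} L. Escauriaza, G. Seregin and V. \v Sver\'ak, $L_{3,\infty}$-solutions of Navier-Stokes equations and backward uniqueness, Russian Math. Surveys 58 (2003).
\bibitem{fs} C. Foias and J.-C. Saut, Asymptotic behavior, as $t\to+\infty$, of solutions of Navier-Stokes equations and nonlinear spectral manifolds, Indiana Univ. Math. J. 33 (1984).
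\bibitem{ft} C. Foias and R. Temam, Some analytic and geometric properties of the solutions of the evolution Navier-Stokes equations, J. Math. Pures Appl. 58 (1979).
\bibitem{gw} Th. Gallay and C. E. Wayne, Long-time asymptotics of the Navier-Stokes and vorticity equations on $\R^3$, Phil. Trans. R. Soc. Lond. A 360 (2002).
\bibitem{ghi} J.-M. Ghidaglia, Some backward uniqueness results, Nonlinear Anal. 10 (1986).
\bibitem{kl} P.-Z. Kow and C.-L. Lin, On decay rate of solutions for the stationary Navier-Stokes equation in an exterior domain, J. Differential Equations 266 (2019).
\bibitem{leray} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, Acta Math. 63 (1934).
\bibitem{luw} C.-L. Lin, G. Uhlmann and J.-N. Wang, Asymptotic behavior of solutions of the stationary Navier-Stokes equations in an exterior domain, arXiv:1008.3953.
\bibitem{masuda} K. Masuda, On the analyticity and the unique continuation theorem for solutions of the Navier-Stokes equation, Proc. Japan Acad. 43 (1967).
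\bibitem{mt} R. McOwen and P. Topalov, Spatial asymptotic expansions in the Navier-Stokes equation, Int. Math. Res. Not. (2024).
\bibitem{mwz} Y. Men, W. Wang and L. Zhao, Asymptotic behavior of the steady Navier-Stokes flow in the exterior domain, arXiv:2001.00377.
\bibitem{ms} T. Miyakawa and M. E. Schonbek, On optimal decay rates for weak solutions to the Navier-Stokes equations in $\R^n$, Math. Bohem. 126 (2001).
\bibitem{poon} C.-C. Poon, Unique continuation for parabolic equations, Comm. Partial Differential Equations 21 (1996).
\bibitem{sch} M. E. Schonbek, Lower bounds of rates of decay for solutions to the Navier-Stokes equations, J. Amer. Math. Soc. 4 (1991).
\end{thebibliography}

\end{document}
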